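\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tp}{T_{\mathrm{poly}}}
\newcommand{\Dp}{D_{\mathrm{poly}}}
\DeclareMathOperator{\HKR}{HKR}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
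\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Hochschild cohomology in positive characteristic]{Hochschild cohomology and Atiyah classes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorem of Kontsevich and Calaque--Van den Bergh on the Todd-twisted HKR-morphism to positive and mixed characteristic. For a smooth scheme of coherent cohomological dimension $n$, this morphism is an isomorphism of derived Gerstenhaber algebras as soon as $(n+1)!$ is invertible. This covers every smooth variety of dimension $d$ in characteristic $p>d+1$, liftable or not.

The condition on $n$ is optimal. For every prime $p$ we give a smooth variety with $n=p-1$ whose Hochschild cohomology is isomorphic to the cohomology of poly-vector fields additively, but not as a graded ring.
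\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a commutative noetherian ring. Let $X$ be a smooth separated $k$-scheme of finite type and constant relative dimension $d$, with tangent bundle $T$ and cotangent bundle $\Omega$. The \emph{coherent cohomological dimension} $\cd(X)$ is the largest $q$ such that $H^q(X,\mathcal F)\neq0$ for some quasi-coherent sheaf $\mathcal F$.

The poly-vector fields $\Tp=\bigoplus_j\wedge^jT[-j]$ carry the exterior product and the Schouten bracket. The complex $\Dp$ of normalized poly-differential operators (in Grothendieck's sense) carries the cup product and the Gerstenhaber bracket. Both are Gerstenhaber algebras in the derived category $D(X)$ of sheaves of $k$-modules. We denote their hypercohomology by $\HT^*(X)$ and $\HH^*(X)$. The second is the Hochschild cohomology of $X$ \cite{Yek}.

If $d!$ is invertible, antisymmetrization defines the Hochschild--Kostant--Rosenberg quasi-isomorphism $\HKR:\Tp\to\Dp$. Under the hypothesis of the theorem below, $\HKR$ has a canonical definition for all $d$ (see \S\ref{sec:hkr}). The Atiyah class $\At\in H^1(X,\End(T)\otimes\Omega)$ gives rise to the Todd class
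\[
\td(X)=\det\frac{\At}{1-e^{-\At}}\ \in\ \bigoplus_qH^q(X,\Omega^q),
\]
which acts on $\Tp$ by contraction. Our main result is the following.

\begin{theorem}[see \S\ref{sec:proof}]\label{thm:main}
Assume that $\cd(X)\le n$ and that $(n+1)!$ is invertible in $k$. Then
\begin{equation}\label{eq:I}
I=\HKR\circ(\td(X)^{1/2}\wedge-):\Tp\longrightarrow\Dp
\end{equation}
is an isomorphism of Gerstenhaber algebras in $D(X)$.
\end{theorem}

Standard vanishing theorems (in case (2) that of Lichtenbaum \cite{Kle}) now give:

\begin{corollary}\label{cor:main}
The map \eqref{eq:I} induces an isomorphism of Gerstenhaber algebras $\HT^*(X)\cong\HH^*(X)$ in each of the following cases.
\begin{enumerate}
\item $k$ is a field of characteristic $p>d+1$.
\item $k$ is a field of characteristic $p>d$, and $X$ is connected and not proper.
\item $X$ is proper over an affine $k$-scheme of finite type, with fibres of dimension at most $n$, and $(n+1)!$ is invertible in $k$.
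\end{enumerate}
\end{corollary}

The hypothesis of Theorem \ref{thm:main} is what one needs to write down the Todd class in degrees $\le n$. One might hope that a different isomorphism exists under a weaker hypothesis, for instance whenever $\Dp$ decomposes additively. This is false in every positive characteristic.

\begin{theorem}[see \S\ref{sec:sharp}]\label{thm:sharp}
Let $k$ be a field of characteristic $p>0$ and let $X$ be the cotangent bundle of the complement of a rational point in $\PP^p$. Then $\cd(X)=p-1$, and $\Tp\cong\Dp$ in $D(\cO_X)$. However, $\HT^*(X)$ and $\HH^*(X)$ are not isomorphic as graded rings.
\end{theorem}

Over a field of characteristic zero, Theorem \ref{thm:main} is due to Calaque and Van den Bergh \cite[Theorem 1.3]{CV}, after Kontsevich \cite{Kon} for the cup product. They work with arbitrary locally free Lie algebroids, whereas we only consider the tangent algebroid. Later extensions concern Hochschild homology \cite{CRV}, other twisting classes \cite{DRW} and dg manifolds \cite{LSX}. All of them are in characteristic zero.

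In characteristic $p$, the earlier results known to us concern the additive structure. The HKR decomposition holds for $p>d$ \cite{Yek}, and for $p=d$ if $X$ is proper \cite{AV}. It can fail for $d=2p$ \cite{ABM}. The first differential that can be non-zero in the HKR spectral sequence is studied in \cite{Mun}.

\begin{remark}
For connected varieties in the range $p>d$ of \cite{Yek}, exactly one case escapes Corollary \ref{cor:main}: $X$ proper and $p=d+1$. We do not decide this case. Theorem \ref{thm:sharp} shows that our bound is optimal in terms of $\cd(X)$, not in terms of $d$.
\end{remark}

The proof of Theorem \ref{thm:main} uses no formality morphism. We regard $\Dp$ as the algebra of distributions on the derived loop group of $X$. The bound on $\cd(X)$ makes this group nilpotent of class at most $n+1$, so that it is the exponential of its Lie algebra. If $X$ has a volume form, a solution of the Kashiwara--Vergne equations with controlled denominators then takes care of the cup product, and a Batalin--Vilkovisky operator takes care of the bracket. The general case follows by passing to the bundle of volume forms.

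\section{Acknowledgement}

The interpretation of $T[-1]$ as a Lie algebra, with enveloping algebra $\Dp$ and with the loop space as its group, is due to Kapranov, Markarian, Ramadoss and Ben-Zvi--Nadler \cite{Kap,Mar,Ram,BN}. The change of variables in \S\ref{sec:cup} is modelled on the approach of Kashiwara and Vergne to the Duflo isomorphism \cite{KV}, in the form given to it in \cite{AT,AET}. The arithmetic input is the denominator estimate for associators of Alekseev, Podkopaeva and \v Severa \cite{APS}.

Splitting the Hochschild complex by Adams operations is classical \cite{Lod}. The cyclic structure on poly-differential operators appears in characteristic zero in \cite{WC}, and we rely on Menichi's homotopy \cite{Men}. The lift in \S\ref{sec:general} is in the spirit of the calculus of densities of \cite{KhV}. The fact that odd Chern characters act by derivations, which we meet in \S\ref{sec:cup}, was proved in characteristic zero in \cite{DRW}.

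\section{Notations and conventions}

We put $R=\mathbb Z[1/(n+1)!]$. Until the end of \S\ref{sec:proof} we assume that $\cd(X)\le n$ and that $k$ is an $R$-algebra. Tensor products are derived, and taken over $\cO=\cO_X$ unless another base is shown. Signs follow the Koszul rule. Operators with $j$ arguments have degree $j$. The Gerstenhaber structure of $\Tp$ is normalized to be the one induced on the cohomology sheaves of $\Dp$. We write $\cD$ for the sheaf of differential operators.

Derived schemes are built from simplicial commutative rings, and morphisms between them are taken up to homotopy. If $Y$ is affine over $X$, we view $\cO_Y$ as a sheaf on $X$. The symbol $\Sym$ denotes derived symmetric powers. For a vector bundle $M$ on any derived scheme one has $\Sym^j(M[1])=\wedge^jM[j]$, naturally in $M$ \cite[I.4.3.2]{Ill}. For $M$ on $X$ we put
\[
\VV(M)=\Spec\Sym(M[1]),\qquad \cO_{\VV(M)}=\bigoplus_j\wedge^jM[j],
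\]
and we call $j$ the \emph{weight}. The $X$-morphisms $Y\to\VV(M)$ correspond to the morphisms $M[1]\to\cO_Y$ in $D(\cO_X)$.

The algebra $\Tp$ is the dual of $S=\cO_{\VV(\Omega)}$. Its product is dual to the addition of $\VV(\Omega)$, and contraction by $H^0(X,S)=\bigoplus_qH^q(X,\Omega^q)$ is the transpose of multiplication. Powers of $\At$ are taken in the ring $H^0(X,\End(T)\otimes S)$, which vanishes in weights $>n$. Accordingly we truncate power series above degree $n$ and put
\[
\td(X)^{1/2}=\exp\Bigl(\frac12\tr\log\frac{\At}{1-e^{-\At}}\Bigr).
\]
All coefficients that occur lie in $R$.

\section{Preliminaries}

\subsection{The loop group}\label{sec:loop}
The derived scheme $\Gamma=X\times_{X\times X}X=\Map(S^1,X)$ is a group over $X$. Powers $\Gamma^r$ are taken over $X$. We write $C=\cO_\Gamma$ and $U=\Dp$, and we recall some standard facts.

On an affine open subset $\Spec A$, the algebra $C$ is represented by the normalized Hochschild complex of $A$, that is, by the bar construction of the augmented $A$-algebra $A\otimes_kA$. The product is the shuffle product, and the group law corresponds to deconcatenation. One has $\mathcal H^{-j}(C)=\Omega^j$, compatibly with products.

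The pairing $\langle D,f_0\otimes\dots\otimes f_j\rangle=f_0D(f_1,\dots,f_j)$ identifies $U$ with the dual of the perfect complex $C$ \cite{Yek}. Thus an $X$-morphism $F:\Gamma^r\to\Gamma^s$ has a direct image $F_*:U^{\otimes r}\to U^{\otimes s}$, the transpose of $F^*$. The cup product is $\mult_*$, where $\mult$ is the group law. The operators of total order $\le d$ form a bounded complex of vector bundles $U_{\le d}$, which is quasi-isomorphic to $U$.

For $m\ge1$, the \emph{Adams operation} $\psi^m$ is the pullback along $g\mapsto g^m$. These operations commute, and $\psi^m$ acts on $\Omega^j$ as $m^j$. On normalized chains $\psi^m$ is a signed sum of permutations of $f_1,\dots,f_j$, and it is related to Connes' operator by
\begin{equation}\label{eq:loday}
\psi^mB=mB\psi^m
\end{equation}
(see \cite[\S\S4.5--4.6]{Lod}). We also write $\psi^m$ for the transposed operation on $U$.

\subsection{The HKR-morphism}\label{sec:hkr}

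\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item If $0<|a-b|\le n$, the integers $m^a-m^b$ $(m\ge1)$ generate the unit ideal of $R$.
\item Let $E=\bigoplus E_a[-a]$ and $F=\bigoplus F_a[-a]$ be finite sums, with $E_a$ vector bundles and $F_a$ quasi-coherent. Let $\psi^m$ act on the $a$-th summands as $m^a$. A morphism $E\to F$ in $D(\cO_X)$ which commutes with all $\psi^m$ is determined by its effect on cohomology sheaves.
\end{enumerate}
\end{lemma}
\begin{proof}
A prime $\ell$ which is not invertible in $R$ exceeds $n+1$. If $m$ is a primitive root modulo $\ell$, then $\ell\nmid m^a-m^b$. This gives (1). In (2), the component $E_a[-a]\to F_b[-b]$ lies in $H^{a-b}(X,E_a^\vee\otimes F_b)$ and is killed by all $m^a-m^b$. So it vanishes unless $a=b$.
\end{proof}

\begin{proposition}\label{prop:hkr}
There is a unique morphism $s:\Omega[1]\to C$ which is the identity on $\mathcal H^{-1}$ and satisfies $\psi^ms=ms$ for all $m$. It defines an isomorphism $\Gamma\cong\VV(\Omega)$ over $X$. Under this isomorphism the unit becomes the zero section and $g\mapsto g^m$ becomes multiplication by $m$.
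\end{proposition}
\begin{proof}
The unit section splits $C$ as $\cO\oplus\tau^{\le-1}C$, and every morphism $\Omega[1]\to C$ lands in the second summand. For $i=0,1$ put $M_i=\Hom(\Omega[1],\tau^{\le-2}C[i])$. This module has a finite filtration by subquotients of the groups $H^{j-1+i}(X,T\otimes\Omega^j)$, $j\ge2$, on which $\psi^m$ acts as $m^j$. Only $j\le n+1$ contributes. By Lemma \ref{lem:weights}(1), the commuting operators $e_m=\psi^m-m$ therefore satisfy a relation $\sum b_me_m=1$ on $M_0\oplus M_1$, where the $b_m$ are polynomials over $R$ in the Adams operations.

The obstruction to lifting the identity of $\Omega[1]$ to $C$ lies in $M_1$ and is killed by all $e_m$. Hence a lift $s_0$ exists. The lifts form a torsor under $M_0$, and $e_ms_0\in M_0$. So $s=s_0-\sum b_me_ms_0$ is the unique lift killed by all $e_m$.

The induced algebra map $\Sym(\Omega[1])\to C$ is the identity of $\wedge^*\Omega$ on cohomology sheaves, so it is an isomorphism. The last assertion restates the properties of $s$.
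\end{proof}

Dualizing, we obtain an isomorphism $\HKR:\Tp\to U$. By Lemma \ref{lem:weights}(2) it is the only one which commutes with the Adams operations and is the identity on cohomology sheaves. In particular it is the antisymmetrization map when $d!$ is invertible. From now on we identify $\Gamma$ with $\VV(\Omega)$ and $U$ with $\Tp$. The exterior product then becomes $\add_*$, where $\add:\Gamma^2\to\Gamma$ is the addition.

\begin{remark}\label{rem:additive}
Only $j\le n$ contributes to $M_1$. So $s_0$ exists as soon as $n!$ is invertible. It still yields an isomorphism $\Tp\cong\Dp$ in $D(\cO_X)$ which is the identity on cohomology sheaves.
\end{remark}

\subsection{The Kashiwara--Vergne equations}
Let $\ch(x,y)=\log(e^xe^y)$. For a Lie polynomial $f(x,y)$, define associative polynomials $\partial_xf$ and $\partial_yf$ by $f=(\partial_xf)x+(\partial_yf)y$. The part of $f(x+h,y+h')$ which is linear in $(h,h')$ is then
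\begin{equation}\label{eq:deriv}
(\partial_xf)(\ad x,\ad y)\,h+(\partial_yf)(\ad x,\ad y)\,h'.
\end{equation}
For a pair $F=(F_1,F_2)$, let $\partial F$ be the $2\times2$ matrix of these derivatives. Traces of such matrices are taken in the module of cyclic words.

\begin{proposition}\label{prop:KV}
There are Lie polynomials $a,b$ over $R$ and a polynomial $r\in u^2R[u]$ such that $F=(e^{\ad a}x,\,e^{\ad b}y)$ satisfies
\begin{align}
\ch(F_1,F_2)&=x+y,\label{eq:KV1}\\
\tr\log\partial F&=\tr\bigl(r(x+y)-r(x)-r(y)\bigr)+\text{linear terms},\label{eq:KV2}\\
r(u)+r(-u)&=\log\frac{e^{u/2}-e^{-u/2}}{u}.\label{eq:KV3}
\end{align}
The first identity holds up to degree $n+1$, and the other two up to degree $n$.
\end{proposition}
\begin{proof}
Let $\Phi$ be a rational Drinfeld associator, and put
\[
e^a=\Phi(x,-x-y),\qquad e^b=e^{-(x+y)/2}\,\Phi(y,-x-y).
\]
By \cite[Theorem 2.1 and Proposition 2.2]{AET}, the three identities hold over $\mathbb Q$ in all degrees, with $\tr\log\partial F$ replaced by the Jacobian cocycle. This is the cocycle on the group of tangential automorphisms which integrates the divergence.

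By the chain rule, $\tr\log\partial F$ is also a cocycle on this prounipotent group. On a derivation $x_i\mapsto[u_i,x_i]$ its derivative is $\sum_i\tr(u_i-x_i\partial_iu_i)$, and $\tr u_i$ is linear. The derivatives in \cite{AET} remove the first letter of a word instead of the last. So, modulo linear terms, the two cocycles differ by the antipode, which only replaces $r(u)$ by $r(-u)$.

By the main theorem of \cite{APS}, we may choose $\Phi$ so that the denominators in its degree $q$ part only involve primes $\le q+1$. Up to degree $n$, taking logarithms and rewriting them as Lie polynomials only requires division by integers $\le n$. So the truncations of $a$ and $b$ are defined over $R$. The same holds for $r=\sum r_qu^q$, because the coefficient of $x^{q-1}y$ in \eqref{eq:KV2} is $qr_q$. Finally, free Lie algebras and modules of cyclic words over $R$ are torsion free, so the truncated identities hold over $R$.
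\end{proof}

\section{Calculus on the loop group}

\subsection{The group law}
Put $\fg=T[-1]$. For $Y=\Gamma^r=\VV(M)$, where $M=\Omega^{\oplus r}$, the set of $X$-morphisms $Y\to\Gamma$ is
\begin{equation}\label{eq:points}
\Gamma(Y)=H^0(X,\fg\otimes\cO_Y)=\bigoplus_{j=1}^{n+1}H^{j-1}(X,T\otimes\wedge^jM).
\end{equation}
It is both a group and an $R$-module. We denote the two projections by $x,y\in\Gamma(\Gamma^2)$.

\begin{proposition}\label{prop:lazard}
There is a morphism $\beta:\fg\otimes\fg\to\fg$ whose $\cO_Y$-bilinear extension makes the $R$-module $\Gamma(Y)$ into a Lie algebra of nilpotency class $\le n+1$. The group law of $\Gamma(Y)$ is $\ch$, and $\beta=\pm\At$.
\end{proposition}
\begin{proof}
Let $\Gamma_i(Y)$ be the sum of the terms with $j\ge i$ in \eqref{eq:points}. If $g\in\Gamma_i(Y)$, then $g^*$ maps the weight $e$ part of $C$ into weights $\ge ei$. The commutator $xyx^{-1}y^{-1}$ is trivial on both axes, so its components have positive weight in both variables. Hence commutators of elements of $\Gamma_i(Y)$ and $\Gamma_j(Y)$ lie in $\Gamma_{i+j}(Y)$, and $\Gamma(Y)$ is nilpotent of class $\le n+1$. By Proposition \ref{prop:hkr}, the map $g\mapsto g^m$ is bijective for $1\le m\le n+1$.

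These are the hypotheses of the Lazard correspondence \cite{Laz}, \cite[Chapter 10]{Khu}. It makes $\Gamma(Y)$ into a Lie $R$-algebra with group law $\ch$. The sum $\oplus$ and the bracket are given by universal group words with exponents in $R$. They are therefore natural in $Y$, and determined by the elements $x\oplus y$ and $[x,y]$ of $\Gamma(\Gamma^2)$.

We have $mx\oplus my=m(x\oplus y)$, so the weight $j$ component of $x\oplus y$ is killed by all $m^j-m$. By Lemma \ref{lem:weights}(1) only $j=1$ survives, and restriction to the axes gives $x\oplus y=x+y$. Similarly, $[x,y]$ vanishes on the axes and $[mx,y]=m[x,y]=[x,my]$. So $[x,y]$ has weight one in each variable, and it is given by a morphism $\beta$.

Modulo $\Gamma_3$, the bracket agrees with the group commutator. Hence $\beta$ is the $\fg$-component of the graded commutator $\fg\otimes\fg\to U$. Let $Q\in\cD_{\le1}$ have symbol $v$, and let $w\in T$. The Hochschild coboundary of $Q\circ w$ is $\pm(v\cup w+w\cup v)$. This gives a chain map to $U$ from the complex
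\[
\cD_{\le1}\otimes T\longrightarrow T\otimes T\qquad\text{(in degrees $1$ and $2$)}.
\]
It is the inclusion on the quasi-isomorphic subcomplex $T[-1]$, and it is the commutator, up to sign, on the subcomplex $T\otimes T[-2]$. Thus $\pm\beta$ is the class of the extension $0\to T\to\cD_{\le1}\otimes T\to T\otimes T\to0$, which is the Atiyah class.
\end{proof}

In particular $\ad x=\pm\At$ in $H^0(X,\End(T)\otimes C)$.

\subsection{Change of variables}\label{sec:change}
In the rest of this section we fix a volume form on $X$. Put $G=\Gamma^2=\VV(M)$, where $M=\Omega^{\oplus2}$ has rank $N=2d$. Let
\[
\delta:\cO[N]=\wedge^NM[N]\longrightarrow\cO_G
\]
be the inclusion of the top weight. Writing $z,z'$ for points of $G$, we define
\[
P:U\otimes U\longrightarrow\cO_G[-N],\qquad P(w)(z')=\langle w(z),\delta(z'-z)\rangle.
\]
Up to signs, $P$ is contraction with the volume form. So it is an isomorphism, and it is the tensor square of an isomorphism $U\cong C[-d]$. Elements of $H^0(X,\cO_G)$ act on $U\otimes U$ by the transpose of multiplication.

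\begin{lemma}\label{lem:jac}
Let $F:G\to G$ be given by Lie polynomials $F_1,F_2$ over $R$ with linear terms $x$ and $y$. Put
\[
J=\exp\bigl((\tr\log\partial F)(\ad x,\ad y)\bigr)\in H^0(X,\cO_G),
\]
where traces are taken on $T$. Then $F^*$ is an isomorphism, and $F^*PF_*=PJ$ in $D(\cO_X)$.
\end{lemma}
\begin{proof}
The map $F^*$ is the identity on cohomology sheaves, hence an isomorphism. Consider
\[
W:G\times G\to G,\qquad W(h,z)=F(z+h)-F(z).
\]
It corresponds to a morphism $\phi=\sum_j\phi_j:M[1]\to\Sym(M[1])\otimes\cO_G$, where $\phi_j$ has weight $j$ in $h$. We have $\phi_0=0$, because $W(0,z)=0$. By \eqref{eq:deriv} and Proposition \ref{prop:lazard}, $\phi_1$ is the transpose of
\[
A=(\partial F)(\ad x,\ad y)\in H^0(X,\End(T^{\oplus2})\otimes\cO_G).
\]

The morphism $W^*\delta$ is $\Sym^N(\phi)$ followed by multiplication. Expand $\Sym^N$ of the direct sum of the weight spaces. Every summand involving a weight $j\ge2$ is mapped to weights $>N$ in $h$, and these are zero. What remains is $\Sym^N(\phi_1)$, the top exterior power of the transpose of $A$. Thus
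\[
W^*\delta=(\det A)(z)\,\delta(h),
\]
where $\det A$ is the pullback of the function $\det$ along the morphism from $G$ to the total space of $\End(T^{\oplus2})$ defined by $A$.

Since $A-1$ has positive weight, a homogeneous function of degree $j$ evaluated at $A-1$ has weight $\ge j$. It therefore vanishes if $j>n$. Newton's identities up to degree $n$ hold over $R$, and they give $\det A=\exp\tr\log A=J$.

Substituting $h=z'-z$, we find $\delta(F(z')-F(z))=J(z)\,\delta(z'-z)$. Pairing with $U\otimes U$ in the variable $z$ proves the lemma.
\end{proof}

\subsection{Invariance under conjugation}
The next lemma is the reason for working in $D(X)$ rather than in $D(\cO_X)$. Let $\kappa:U\otimes_kU\to U\otimes U$ be the canonical map.

\begin{lemma}\label{lem:inv}
If $F=(axa^{-1},byb^{-1})$ with $a,b\in\Gamma(G)$, then $F^*P\kappa=P\kappa$ in $D(X)$.
\end{lemma}
\begin{proof}
Consider the maps $c,c_0:\Gamma^2\to\Gamma$ given by $c(g,x)=gxg^{-1}$ and $c_0(g,x)=x$. We have $\Gamma^2=\Map(S^1\vee S^1,X)$, and $c,c_0$ come from two freely homotopic loops in $S^1\vee S^1$. So they are homotopic over $k$, though in general not over $X$. All these derived schemes have the same underlying space as $X$. Hence $c^*=c_0^*:C\to C\otimes C$ in $D(X)$.

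Let $\sigma:G\to\Gamma^4$ be the map $(a,x,b,y)$. The composite of $C\otimes_kC\to C\otimes C$ with $F^*$ can be written as
\[
C\otimes_kC\xrightarrow{\,c^*\otimes_kc^*\,}C^{\otimes2}\otimes_kC^{\otimes2}\longrightarrow C^{\otimes4}\xrightarrow{\ \sigma^*\ }C\otimes C.
\]
Replacing $c$ by $c_0$ turns this into the canonical map. Since $P$ is a tensor square, $P\kappa$ factors through a shift of that canonical map, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The map $I$ is an isomorphism and preserves the unit. In \S\ref{sec:cup} and \S\ref{sec:bracket} we assume that $X$ has a volume form $\vol$. Then $\tr\At=0$.

\subsection{The cup product}\label{sec:cup}
Take $F$ and $r$ from Proposition \ref{prop:KV}. By Proposition \ref{prop:lazard}, $F$ defines a morphism $G\to G$ of the kind considered in Lemma \ref{lem:inv}, and $\mult\circ F=\add$ by \eqref{eq:KV1}. Put $\theta=\exp(-\tr r(\ad x))\in H^0(X,C)$. The linear terms in \eqref{eq:KV2} evaluate to zero, so
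\[
J=\theta(x)\,\theta(y)\,\theta(x+y)^{-1}.
\]
Lemmas \ref{lem:jac} and \ref{lem:inv} give $F^*PF_*J^{-1}\kappa=P\kappa=F^*P\kappa$. Cancelling $F^*P$, we get $F_*J^{-1}\kappa=\kappa$. Therefore
\[
\mult_*\kappa=\mult_*F_*J^{-1}\kappa=\add_*J^{-1}\kappa=\theta\circ\add_*\circ(\theta^{-1}\otimes\theta^{-1})\circ\kappa.
\]
This says that $\theta:(\Tp,\wedge)\to(U,\cup)$ is an isomorphism of algebras in $D(X)$.

By \eqref{eq:KV3} and $\tr\At=0$, we have $\theta=\td(X)^{1/2}e^{-o}$, where $o$ comes from the odd part of $r$. It remains to remove $o$, and we may assume $n\ge1$. Inversion on $\Gamma$ is the map $x\mapsto-x$. It induces an automorphism for $\wedge$ and an anti-automorphism for $\cup$. As $\cup$ is commutative in $D(X)$, conjugating $\theta$ by inversion shows that $\td(X)^{1/2}e^{o}$ is also an algebra isomorphism. Hence $e^{2o}$ is an automorphism of $(\Tp,\wedge)$ in $D(X)$, and so are its powers.

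It follows that
\[
\add_*\circ\bigl(e^{t\,o(x+y)}-e^{t\,o(x)+t\,o(y)}\bigr)\circ\kappa
\]
vanishes for $t=0,2,\dots,2n$. This expression is a polynomial in $t$ of degree $\le n$, and the corresponding Vandermonde determinant is invertible in $R$. So it vanishes identically. Thus $e^o$ is an algebra automorphism, and $I=\theta e^o$ respects the product.

\subsection{The Lie bracket}\label{sec:bracket}
Let $\cP(j)$ be the sheaf of all poly-differential operators with $j$ arguments. It is a left $\cD$-module by composition. The map
\[
\cD\otimes\cP(j)\to\cP(j+1),\qquad Q\otimes D\mapsto Q\circ\bigl(f_0D(f_1,\dots,f_j)\bigr),
\]
is bijective, as one sees by filtering by the order in $f_0$. Since $\Omega^d$ is a right $\cD$-module, we get a bijection
\[
\cP(j)\to\Omega^d\otimes_{\cD}\cP(j+1),\qquad D\mapsto\widehat D=\vol\otimes f_0D(f_1,\dots,f_j).
\]
This is integration by parts. Permuting $f_0,\dots,f_j$ cyclically makes $\cP$ into a cyclic operad with multiplication. The verification is the same as for a symmetric algebra \cite[\S4]{Men}, because substitution in the arguments is $\cD$-linear.

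Let $\Delta:U\to U[-1]$ be the resulting Connes operator, so that $\widehat{\Delta D}=\pm\widehat D\circ B$. Menichi \cite[\S6]{Men} proves that in any cyclic operad with multiplication, on normalized cochains of degrees $i$ and $j$,
\begin{equation}\label{eq:BV}
[D,E]\simeq(-1)^i\bigl(\Delta(D\cup E)-\Delta D\cup E-(-1)^{i(j-1)}\Delta E\cup D\bigr),
\end{equation}
with his sign conventions. His homotopy is an explicit formula in the operad operations, so \eqref{eq:BV} holds in $D(X)$. Passing to cohomology sheaves, the same formula expresses the bracket of $\Tp$ through $\wedge$ and the operator $\Delta_0$ induced by $\Delta$. In view of \S\ref{sec:cup}, it suffices to prove the following lemma.

\begin{lemma}
In $D(X)$ one has $\Delta\circ\HKR=\HKR\circ\Delta_0$, and $\Delta_0$ commutes with $\td(X)^{1/2}\wedge-$.
\end{lemma}
\begin{proof}
Let $E$ and $F$ be perfect complexes. A class in $H^0(X,F\otimes\cD\otimes E^\vee)$ defines a morphism $E\to F$ in $D(X)$. This construction is compatible with composition, on either side, with morphisms of $D(\cO_X)$.

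Integration by parts does not raise the total order. So $\Delta$ preserves $U_{\le d}$, and it acts there by differential operators. Thus $\HKR^{-1}\Delta\HKR$ comes from a class with components
\[
\Delta_{a,b}\in H^{a-b-1}(X,\wedge^bT\otimes\cD\otimes\Omega^a).
\]
The coefficient sheaves are quasi-coherent, so $\Delta_{a,b}=0$ unless $0\le a-b-1\le n$. By \eqref{eq:loday} we have $\Delta\psi^m=m\psi^m\Delta$ on $U_{\le d}$. Hence $\Delta_{a,b}$ is killed by all $m^a-m^{b+1}$. By Lemma \ref{lem:weights}(1) only the components with $a=b+1$ survive, and they make up $\Delta_0$.

On cohomology sheaves $B$ is the de Rham differential, so $\Delta_0$ is its formal adjoint up to sign. Consequently $[\Delta_0,\alpha\wedge-]=\pm\,d\alpha\wedge-$ for every local form $\alpha$. Applying this to \v Cech cocycles, we see that contraction with $\alpha\in H^q(X,\Omega^q)$ commutes with $\Delta_0$ in $D(X)$ whenever $d\alpha=0$ in $H^q(X,\Omega^{q+1})$.

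The classes $\tr\At^q$ have this property. Indeed, pullback to the flag bundle of $T$ is injective on Hodge cohomology. On the flag bundle, $\tr\At^q$ is a sum of powers of Atiyah classes of line bundles, and these are represented by the closed forms $d\log g_{ij}$.
\end{proof}

\subsection{The general case}\label{sec:general}
Let $\pi:Y\to X$ be the $\mathbb G_m$-torsor of volume forms. Since $\pi$ is affine, $\cd(Y)\le n$. The tangent bundle of $Y$ is an extension of $\pi^*T$ by the trivial line bundle spanned by the Euler field $e$. Hence $Y$ has a volume form, and $\tr\At_Y^q=\pi^*\tr\At_X^q$ for $q\ge1$. By what we have proved, $I_Y$ respects both operations. So does $\pi_*I_Y$, because $R\pi_*$ is lax monoidal and agrees with $\pi_*$ on the complexes involved.

Let $T'\subset\pi_*\Tp(Y)$ and $U'\subset\pi_*\Dp(Y)$ be the parts of degree zero for the $\mathbb G_m$-action. They are direct summands and are closed under both operations. We denote both inclusions by $i$. Restricting the arguments of an operator to $\cO_X\subset\pi_*\cO_Y$ defines a map $\rho:U'\to U$, compatible with both operations and with the $\psi^m$. On cohomology sheaves it induces the projection $\rho:T'\to\Tp$.

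Let $h:T'\to U'$ be the degree zero block of $\pi_*\HKR_Y$. It commutes with the $\psi^m$, so Lemma \ref{lem:weights}(2) gives
\[
ih=(\pi_*\HKR_Y)\,i,\qquad\rho h=\HKR_X\rho.
\]
Put $I'=h\circ(\td(X)^{1/2}\wedge-)$. Then $iI'=(\pi_*I_Y)\,i$ and $\rho I'=I_X\rho$. As $i$ is split injective, $I'$ respects both operations in $D(X)$.

We claim that $\rho:T'\to\Tp$ has a $k$-linear section. A local volume form $s$ trivializes $Y$, and so defines a local multiplicative section $\sigma_s$ of $\rho$. It also defines a divergence $\dv_s$ on $\Tp$, by transporting the de Rham differential. We choose signs so that $\dv_s(f\gamma)=f\dv_s\gamma+df\wedge\gamma$. For an invertible function $g$ one has
\[
\sigma_{gs}(\gamma)=\sigma_s(\gamma)+e\wedge\sigma_s(d\log g\wedge\gamma),\qquad
\dv_{gs}\gamma=\dv_s\gamma+d\log g\wedge\gamma.
\]
Hence
\[
\lambda(\gamma)=\sigma_s(\gamma)-e\wedge\sigma_s(\dv_s\gamma)
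\]
does not depend on $s$, and $\rho\lambda=\mathrm{id}$. This proves the claim.

We now have $I_X=\rho I'\lambda$. If $\mu$ denotes either the product or the bracket, then
\[
\mu\,(I_X\otimes_kI_X)=\rho I'\mu\,(\lambda\otimes_k\lambda)=I_X\rho\,\mu\,(\lambda\otimes_k\lambda)=I_X\,\mu.
\]
This completes the proof of Theorem \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Let $k$ be a field of characteristic $p$. The variety in Theorem \ref{thm:sharp} is
\[
X=\Bigl\{(z,w,u,v)\in(\mathbb A^p\setminus0)\times\mathbb A^p\times\mathbb A^1\times\mathbb A^1:\ \sum z_iw_i+uv=0\Bigr\}\Big/\mathbb G_m,
\]
where $z_i,u$ have degree $1$ and $w_i,v$ have degree $-1$. The coordinates $z$ define an affine morphism $X\to\PP^{p-1}$, with section $Z=\{w=u=v=0\}$. Hence $\cd(X)=p-1$, and Remark \ref{rem:additive} gives $\Tp\cong\Dp$ in $D(\cO_X)$. Let $\mathcal N$ be the normal bundle of $Z$.

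\subsection{A Yoneda algebra}

\begin{lemma}\label{lem:ext}
The space $\Ext^2_X(\cO_Z,\cO_Z)$ has a basis $t,\xi$ such that $t\xi=\xi t$, $t^p=0$ and $\xi^p\neq0$. The edge map to $H^0(Z,\wedge^2\mathcal N)$ kills $t$.
\end{lemma}
\begin{proof}
We work equivariantly on the hypersurface. By \cite[Theorem 4]{Tate}, $\cO_Z$ has a locally free resolution $K$, obtained by adjoining exterior variables $\eta_1,\dots,\eta_p,\eta_u,\eta_v$ and a divided power variable $\tau$, with
\[
d\eta_i=w_i,\qquad d\eta_u=u,\qquad d\eta_v=v,\qquad d\tau=\sum z_i\eta_i+u\eta_v.
\]
Let $\partial_i,\partial_u,\partial_v$ and $t$ be the derivatives with respect to these variables. The operators
\[
t,\qquad e=\partial_u,\qquad f=\partial_v-\eta_ut
\]
commute with $d$ in the graded sense. The operator $t$ commutes with $e$ and $f$, and we have $e^2=0$ and $ef+fe=-t$. The operators $t$ and $\xi=ef$ are $\mathbb G_m$-invariant, so they define classes in $\Ext^2_X(\cO_Z,\cO_Z)$. Moreover $\xi^2=-t\xi$, whence $\xi^p=(-t)^{p-1}\xi$.

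The Ext groups are the hypercohomology of
\[
\mathcal Hom(K,\cO_Z)=\cK\ \oplus\ \bigl(\cK(1)\oplus\cK(-1)\bigr)[-1]\ \oplus\ \cK\,\partial_u\partial_v.
\]
Here $\cK=\wedge^*(\cO_Z(-1)^{p})[t]$, with differential $\partial_i\mapsto\pm z_it$. This is the direct sum of the truncated Koszul complexes
\[
\cK_j=\bigl(\wedge^j(\cO_Z(-1)^p)\to\dots\to\cO_Z(-1)^p\,t^{j-1}\to\cO_Z\,t^j\bigr)\simeq\Omega^j_Z[-j].
\]
The sheaves $\cO_Z(-1),\dots,\cO_Z(1-p)$ have no cohomology, and $\cK_j$ is exact for $j\ge p$. Hence $H^*(Z,\cK)=k[t]/(t^p)$. Also $H^1(Z,\cK(\pm1))=0$, because $H^1(Z,\cO_Z(\pm1))=H^0(Z,\Omega_Z(\pm1))=0$.

So $\Ext^2$ has the basis $t,\ \partial_u\partial_v$. In this description $\xi$ is $\partial_u\partial_v-t$, and $\xi^p$ is $\pm t^{p-1}\partial_u\partial_v$, which is not zero. Finally $t$ is locally a coboundary in $\cK_1$, so the edge map kills it.
\end{proof}

\subsection{End of the proof}
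We have $\HT^2(X)=H^0(X,\wedge^2T)\oplus H^1(X,T)\oplus H^2(X,\cO)$, and the $p$-th power map is additive on this space. It vanishes on the last two summands because $\cd(X)<p$. It vanishes on the first because a bivector is locally a sum of commuting elements of square zero. Thus every element of $\HT^2(X)$ has zero $p$-th power.

Let $\Pi$ be the canonical Poisson bivector of the cotangent bundle $X$. By the additive decomposition, it lifts to a class $\widetilde\Pi\in\HH^2(X)$. Consider the ring homomorphism
\[
\chi:\HH^*(X)=\Ext^*_{X\times X}(\cO_X,\cO_X)\longrightarrow\Ext^*_X(\cO_Z,\cO_Z)
\]
given by the action on $\cO_Z$. On cohomology sheaves it is the projection $\wedge^*T\to\wedge^*\mathcal N$. The image of $\Pi$ in $H^0(Z,\wedge^2\mathcal N)$ is not zero: $Z$ has dimension $p-1$ in a symplectic variety of dimension $2p$, so it is not coisotropic.

By Lemma \ref{lem:ext}, we therefore have $\chi(\widetilde\Pi)=c\,\xi+c't$ with $c\ne0$. It follows that
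\[
\chi(\widetilde\Pi^{\,p})=c^p\xi^p\neq0.
\]
So $\HH^2(X)$ contains an element with non-zero $p$-th power, and the two graded rings are not isomorphic.\qed

\begin{remark}
The bivector $\Pi$ extends to the projective completion $\overline X$ of $T^*\PP^p$, since it is locally a sum of products of vector fields which extend. Its $p$-th power in $\HT^*(\overline X)$ is zero. Restriction to $X$ shows that no lift of $\Pi$ to $\HH^2(\overline X)$ has this property. So the HKR filtration has no multiplicative splitting on $\overline X$, a smooth projective variety which is defined over $\mathbb Z$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AET} A.~Alekseev, B.~Enriquez and C.~Torossian, \emph{Drinfeld associators, braid groups and explicit solutions of the Kashiwara--Vergne equations}, Publ. Math. IH\'ES \textbf{112} (2010). Numbering as in arXiv:0903.4067.

\bibitem{APS} A.~Alekseev, M.~Podkopaeva and P.~\v Severa, \emph{On rational Drinfeld associators}, Selecta Math. \textbf{17} (2011), arXiv:1002.2331.

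\bibitem{AT} A.~Alekseev and C.~Torossian, \emph{The Kashiwara--Vergne conjecture and Drinfeld's associators}, Ann. of Math. \textbf{175} (2012).

\bibitem{ABM} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem{AV} B.~Antieau and G.~Vezzosi, \emph{A remark on the Hochschild--Kostant--Rosenberg theorem in characteristic $p$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{20} (2020).

\bibitem{BN} D.~Ben-Zvi and D.~Nadler, \emph{Loop spaces and Langlands parameters}, arXiv:0706.0322.

\bibitem{CRV} D.~Calaque, C.~Rossi and M.~Van den Bergh, \emph{C\u ald\u araru's conjecture and Tsygan's formality}, Ann. of Math. \textbf{176} (2012).

\bibitem{CV} D.~Calaque and M.~Van den Bergh, \emph{Hochschild cohomology and Atiyah classes}, Adv. Math. \textbf{224} (2010), arXiv:0708.2725.

\bibitem{DRW} V.~Dolgushev, C.~Rogers and T.~Willwacher, \emph{Kontsevich's graph complex, GRT, and the deformation complex of the sheaf of polyvector fields}, Ann. of Math. \textbf{182} (2015).

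\bibitem{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem{Kap} M.~Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. \textbf{115} (1999).

\bibitem{KV} M.~Kashiwara and M.~Vergne, \emph{The Campbell--Hausdorff formula and invariant hyperfunctions}, Invent. Math. \textbf{47} (1978).

\bibitem{KhV} H.~Khudaverdian and Th.~Voronov, \emph{On odd Laplace operators. II}, Amer. Math. Soc. Transl. Ser. 2, \textbf{212} (2004).

\bibitem{Khu} E.~Khukhro, \emph{$p$-automorphisms of finite $p$-groups}, London Math. Soc. Lecture Note Ser. 246, Cambridge, 1998.

\bibitem{Kle} S.~Kleiman, \emph{On the vanishing of $H^n(X,F)$ for an $n$-dimensional variety}, Proc. Amer. Math. Soc. \textbf{18} (1967).

\bibitem{Kon} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003).

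\bibitem{Laz} M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. \textbf{71} (1954).

\bibitem{LSX} H.-Y.~Liao, M.~Sti\'enon and P.~Xu, \emph{Duflo--Kontsevich-type isomorphisms for Tamarkin--Tsygan calculi of dg manifolds}, arXiv:2608.07362.

\bibitem{Lod} J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Grundlehren Math. Wiss. 301, Springer, 1998.

\bibitem{Mar} N.~Markarian, \emph{The Atiyah class, Hochschild cohomology and the Riemann--Roch theorem}, J. London Math. Soc. \textbf{79} (2009).

\bibitem{Men} L.~Menichi, \emph{Batalin--Vilkovisky algebras and cyclic cohomology of Hopf algebras}, $K$-Theory \textbf{32} (2004). Numbering as in arXiv:math/0311276.

\bibitem{Mun} J.~Mundinger, \emph{On the differentials of the Hochschild--Kostant--Rosenberg spectral sequence}, arXiv:2410.01894.

\bibitem{Ram} A.~Ramadoss, \emph{The big Chern classes and the Chern character}, Internat. J. Math. \textbf{19} (2008).

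\bibitem{Tate} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957).

\bibitem{WC} T.~Willwacher and D.~Calaque, \emph{Formality of cyclic cochains}, Adv. Math. \textbf{231} (2012).

\bibitem{Yek} A.~Yekutieli, \emph{The continuous Hochschild cochain complex of a scheme}, Canad. J. Math. \textbf{54} (2002).

\end{thebibliography}

\end{document}
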